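\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ovcM}{\overline{\mathcal{M}}}
\newcommand{\hGamma}{\widehat{\Gamma}}
\newcommand{\bfd}{\mathbf{d}}
\newcommand{\iu}{\mathbf{i}}
\newcommand{\frs}{\mathfrak{s}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
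\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\ovNE}{\overline{\operatorname{NE}}}

\begin{document}

\title{A maximum principle for the Gamma conjectures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the compatibility of the Stokes filtration of the quantum connection of a Fano manifold $X$ with the $\hGamma$-integral structure, over the whole K\"ahler moduli space. We measure the failure of this compatibility by two functions and prove that they are plurisubharmonic. A local-to-global theorem follows. Suppose that $X$ has morphisms $f_i\colon X\to Y_i$, each smooth or with homogeneous target, and that a nonnegative combination of the classes $-K_{X/Y_i}$ is ample. Then the compatibility holds for $X$ if and only if it holds for the curves contracted by each $f_i$. We verify the latter condition for projective bundles and for relative complete intersections of index at least two. This proves the topological form of the Sanda--Shamoto conjecture for a class of Fano manifolds defined in terms of their contractions, without using a mirror. The conjecture for arbitrary Fano manifolds remains open.
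\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Gamma conjectures over the K\"ahler moduli space}

Let $X$ be a Fano manifold and let $H^\bullet(X)$ be the even part of its complex cohomology. Genus-zero Gromov--Witten invariants define products $\star_\tau$ on $H^\bullet(X)$, indexed by $\tau\in H^2(X,\bC)$, and a flat connection with an irregular singularity at $z=0$. Let $K$ be the topological $K$-group $K^0(X)$ modulo torsion, with its Euler pairing $\chi$. The Gamma class $\hGamma_X$ attaches a flat section $\frs_E(\tau,z)$ to each $E\in K_\bC=K\otimes\bC$ \cite{Iri09,KKP}.

The Gamma conjectures predict that the behaviour of these sections as $z\to0$ respects the lattice $K$. Gamma conjecture I of Galkin, Golyshev and Iritani \cite{GGI} says that at $\tau=0$ the section of fastest decay is that of $\cO_X$. Galkin, Hu, Iritani, Ke, Li and Su found counterexamples, and asked what survives for general $\tau$.

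\begin{question}[{\cite[\S6.2]{GHIKLS}}]\label{ques}
Suppose that $(c_1(X)\star_\tau)$ has a simple rightmost eigenvalue. Is the principal asymptotic class $A_X(\tau)$ proportional to $\hGamma_X\Ch(V)$ for some $V\in K$? Is $\chi(V,V)=1$, and is $V$ the class of an exceptional object?
\end{question}

The principal asymptotic class describes the first step of a filtration. Put
\[
g_\tau(E)=\lim_{z\to+0}z\log\|\frs_E(\tau,z)\|,\qquad
F^a_\tau=\{E\in K_\bC: g_\tau(E)\le a\}\quad(a\in\bR).
\]
We call $F_\tau$ the \emph{Stokes filtration}. A subspace $F\subset K_\bC$ is \emph{rational} if it is spanned by $F\cap K$. In that case we write $\disc(F)$ for the absolute value of the determinant of $\chi$ on $F\cap K$, and we call $F$ \emph{unimodular} if $\disc(F)=1$.

\begin{defn}\label{def:integral}
The Fano manifold $X$ is \emph{$\hGamma$-rational} (resp.\ \emph{$\hGamma$-integral}) if $F^a_\tau$ is rational (resp.\ unimodular) for all $\tau\in H^2(X,\bC)$ and $a\in\bR$.
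\end{defn}

Every Fano manifold is expected to have both properties. The first is the compatibility of Betti and Stokes structures proposed by Katzarkov, Kontsevich and Pantev \cite{KKP}. The second is Galkin's topological form \cite[Conjecture 2.13]{Iri23} of the conjecture of Sanda and Shamoto \cite{SaSh}, for $\tau\in H^2(X,\bC)$; see Proposition \ref{prop:conj}.

\subsection{Gamma conjectures and explicit solutions}

Statements of this kind have been proved for Grassmannians \cite{GGI}, toric Fano manifolds \cite{Iri09,FaZh}, Fano complete intersections of index greater than one in projective spaces \cite{SaSh}, quadrics \cite{HuKe}, del Pezzo surfaces \cite{HKLSu} and Milnor hypersurfaces \cite{HKLSo}. These proofs use a mirror of $X$, or explicit knowledge of its quantum cohomology.

A morphism $f\colon X\to Y$ defines a simpler \emph{exceptional} quantum connection, which counts only the curves contracted by $f$. It lives on a boundary stratum of the K\"ahler moduli space \cite[\S6.1]{GHIKLS}. We call $f$ \emph{$\hGamma$-rational} or \emph{$\hGamma$-integral} if this connection satisfies Definition \ref{def:integral}. Shen and Shoemaker \cite{ShSh} determined its asymptotic classes for projective bundles, blow-ups and standard flips.

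Near such a stratum the eigenvalues of $(c_1(X)\star_\tau)$ gather in clusters. The exceptional connection sees the Stokes data between different clusters, but not the data inside a cluster. For a projective bundle, each cluster carries the entire quantum cohomology of the base \cite{IrKo}. We shall show that several boundary strata together can nevertheless control all the Stokes data.

\subsection{A maximum principle}

The group $\Aut(\bC)$ of all field automorphisms acts on $K_\bC$ through the second factor. We define the \emph{rationality defect}
\[
\Delta(\tau)=\sup\{g_\tau(\sigma E)-g_\tau(E):\sigma\in\Aut(\bC),\ 0\ne E\in K_\bC\}.
\]
It vanishes identically if and only if $X$ is $\hGamma$-rational. In that case we define the \emph{integrality defect}
\[
\Phi(\tau)=\int_{\bR}\log\disc(F^a_\tau)\,da ,
\]
which vanishes identically if and only if $X$ is $\hGamma$-integral. Our first result holds for every Fano manifold. It combines \textbf{Theorems \ref{thm:Delta}, \ref{thm:Phi} and \ref{thm:gamma}}.

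\begin{thm}\label{mainA}
The function $\Delta$ is plurisubharmonic on $H^2(X,\bC)$, and so is $\Phi$ when it is defined. If $\Psi\in\{\Delta,\Phi\}$ is not identically zero, then there are $c>0$ and a class $\gamma$ in the Mori cone of $X$ such that $c_1(X)\cdot\gamma=1$ and
\[
\max_{y\in H^2(X,\bR)}\Psi(x+\iu y)\ \ge\ c\,e^{x\cdot\gamma}\qquad\text{for all }x\in H^2(X,\bR).
\]
\end{thm}

Thus a failure of the conjecture cannot decay too quickly towards the boundary of the K\"ahler moduli space.

\subsection{From the boundary to the interior}

Call a morphism $f\colon X\to Y$ of Fano manifolds \emph{tame} if $f$ is smooth or $Y$ is a rational homogeneous space. The second case puts no condition on the fibres. Write $-K_{X/Y}=c_1(X)-f^*c_1(Y)$. Our main result is proved in Section \ref{sec:boundary}.

\begin{thm}\label{mainB}
Let $X$ be a Fano manifold with tame morphisms $f_i\colon X\to Y_i$, $1\le i\le k$. Suppose that $\sum_i a_i(-K_{X/Y_i})$ is ample for some $a_i\ge0$. Then $X$ is $\hGamma$-integral if and only if every $f_i$ is $\hGamma$-integral. The same holds with ``rational'' in place of ``integral''.
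\end{thm}

Nothing is assumed about the Stokes data of the $Y_i$. In \textbf{Theorem \ref{thm:CI}} we verify the condition on $f_i$ for relative complete intersections of index at least two (Definition \ref{def:CI}). This gives an unconditional statement.

\begin{cor}\label{mainC}
Let $X$ be a Fano manifold with morphisms $f_i\colon X\to Y_i$. Suppose that each $f_i$ is the projectivization of a vector bundle, or a relative complete intersection of index at least two over a rational homogeneous space. If $\sum_i a_i(-K_{X/Y_i})$ is ample for some $a_i\ge0$, then $X$ is $\hGamma$-integral. In particular, whenever $A_X(\tau)$ is defined, it is proportional to $\hGamma_X\Ch(V)$ for some $V\in K$ with $\chi(V,V)=\pm1$.
\end{cor}

These results do not settle Question \ref{ques} in general. Theorem \ref{mainB} gives no information in Picard number one. We also do not determine the sign of $\chi(V,V)$, and we do not lift $V$ to the derived category.

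\subsection*{Organization of the paper}

Section \ref{sec:prelim} recalls the $\hGamma$-integral structure and compares Definition \ref{def:integral} with the conjectures in the literature. Section \ref{sec:growth} studies $g_\tau(E)$ as a function of $\tau$. We prove Theorem \ref{mainA} in Section \ref{sec:max} and Theorem \ref{mainB} in Section \ref{sec:boundary}. Section \ref{sec:CI} treats relative complete intersections and gives examples.

\section{Preliminaries}\label{sec:prelim}

\subsection{The $\hGamma$-integral structure}

We follow \cite{Iri09} and \cite[\S1]{Iri23}. Let $n=\dim X$, $N=\dim H^\bullet(X)$ and $c_1=c_1(X)$. Let $\mu$ act on $H^{2p}(X)$ by $p-n/2$. Let $\{\phi_i\}$, $\{\phi^i\}$ be dual bases for the Poincar\'e pairing $(\cdot,\cdot)$. Set
\[
S(\tau,z)\alpha=e^{-\tau/z}\alpha+\sum_i\sum_{\bfd\ne0}\Big\langle\frac{e^{-\tau/z}\alpha}{-z-\psi},\phi^i\Big\rangle_{0,2,\bfd}e^{\tau\cdot\bfd}\phi_i
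\]
and
\[
\frs_E(\tau,z)=(2\pi)^{-n/2}S(\tau,z)z^{-\mu}z^{c_1}\big(\hGamma_X\Ch(E)\big).
\]
Here $\Ch=\sum_p(2\pi\iu)^p\ch_p$, and $\hGamma_X$ is the product of $\Gamma(1+\delta)$ over the Chern roots $\delta$ of $TX$. The sections $\frs_E$ are holomorphic in $(\tau,\log z)$, and $E\mapsto\frs_E(\tau,z)$ is an isomorphism $K_\bC\to H^\bullet(X)$. For $\xi\in H^2(X,\bC)$ and a line bundle $L$ we have
\begin{gather}
\partial_\xi\frs_E=-z^{-1}\xi\star_\tau\frs_E,\qquad z\partial_z\frs_E=z^{-1}c_1\star_\tau\frs_E-\mu\frs_E,\label{eq:flat}\\
\frs_E(\tau-2\pi\iu c_1(L),z)=\frs_{E\otimes L}(\tau,z),\label{eq:mon}\\
\big(\frs_E(\tau,e^{-\pi\iu}z),\frs_{E'}(\tau,z)\big)=\chi(E,E').\label{eq:pair}
\end{gather}
We extend $\chi$ bilinearly to $K_\bC$. It is unimodular on $K$ by Poincar\'e duality. From \eqref{eq:flat} we get
\begin{equation}\label{eq:hom}
\frs_E(\tau+wc_1,e^wz)=e^{-w\mu}\frs_E(\tau,z)\qquad(w\in\bC).
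\end{equation}
By the degree axiom, replacing $\tau$ by $\tau+wc_1$ multiplies the eigenvalues of $(c_1\star_\tau)$ by $e^w$.

\subsection{The exceptional quantum connection}\label{subsec:exc}

Let $f\colon X\to Y$ be a morphism to a projective variety. We define $\star^f_\tau$, $S^f$ and $\frs^f_E$ by keeping only the classes $\bfd$ with $f_*\bfd=0$. Let $L$ be the pull-back of an ample line bundle on $Y$ and put $\kappa=c_1(L)$. Define unipotent operators $U_s$ on $K_\bC$ by
\[
\Ch(U_sE)=e^{s\kappa}\Ch(E).
\]
They preserve $\chi$, and $U_{2\pi\iu}E=E\otimes L$. The product $\star_{\tau-s\kappa}$ is a polynomial in $e^{-s}$ with constant term $\star^f_\tau$. The definitions give
\begin{equation}\label{eq:limit}
\frs^f_E(\tau,z)=\lim_{s\to+\infty}\frs_{U_{-s}E}(\tau-s\kappa,z).
\end{equation}
Hence \eqref{eq:flat}--\eqref{eq:hom} also hold for $\frs^f_E$ and $\star_\tau^f$. We write $g^f_\tau$ and $F^{f,a}_\tau$ for the corresponding growth rates and filtration.

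\subsection{The Stokes filtration}

In the variable $t=1/z$, the second equation of \eqref{eq:flat} reads
\begin{equation}\label{eq:ode}
d\frs/dt=\big(-(c_1\star_\tau)+\mu/t\big)\frs .
\end{equation}
Call the numbers $-\Re u$, for $u$ an eigenvalue of $(c_1\star_\tau)$, the \emph{exponents} at $\tau$. We use Perron's theorem on asymptotically constant linear systems (see \cite[Chapter IV]{Cop}). It says that for $E\ne0$ the limit $g_\tau(E)$ exists and is an exponent, and that $\dim F^a_\tau$ is the number of exponents $\le a$, counted with multiplicity. We put $g_\tau(0)=-\infty$ and $F_\tau^{<a}=\{E:g_\tau(E)<a\}$. By \eqref{eq:mon} and \eqref{eq:hom},
\begin{equation}\label{eq:gsym}
g_{\tau-2\pi\iu c_1(L)}(E)=g_\tau(E\otimes L),\qquad g_{\tau+sc_1}(E)=e^sg_\tau(E)\quad(s\in\bR).
\end{equation}
For a subspace $F$ put ${}^\perp F=\{E:\chi(E,F)=0\}$ and $F^\perp=\{E:\chi(F,E)=0\}$.

\begin{lemma}\label{lem:dual}
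If $g_{\tau+\pi\iu c_1}(E)+g_\tau(E')<0$, then $\chi(E,E')=0$. Moreover
\[
{}^\perp(F^{<a}_\tau)=F^{-a}_{\tau+\pi\iu c_1},\qquad F^a_\tau=(F^{<-a}_{\tau+\pi\iu c_1})^\perp .
\]
The same holds for exceptional quantum connections.
\end{lemma}

\begin{proof}
By \eqref{eq:hom}, $\frs_E(\tau,e^{-\pi\iu}z)=e^{\pi\iu\mu}\frs_E(\tau+\pi\iu c_1,z)$. Under the hypothesis, the left side of \eqref{eq:pair} therefore tends to zero as $z\to+0$. The exponents at $\tau+\pi\iu c_1$ are the negatives of those at $\tau$, so the two equalities follow by counting dimensions.
\end{proof}

If $F$ is unimodular, then $K$ is the direct sum of $F\cap K$ and ${}^\perp F\cap K$, and also of $F\cap K$ and $F^\perp\cap K$. The Gram matrices of these decompositions are block triangular. Hence ${}^\perp F$ and $F^\perp$ are unimodular.

We recall \cite[Conjecture 2.13]{Iri23}. The quantum connection is of exponential type at $\tau=0$ by \cite{Chen}; the conjecture is stated at any $\tau$ where this property holds. Let $\phi$ be a phase such that distinct eigenvalues $u$ have distinct values of $\Im(e^{-\iu\phi}u)$. Then $K_\bC$ has a semiorthogonal decomposition $\bigoplus_u\cV_u$. The dimension of $\cV_u$ is the multiplicity of $u$. For $E\in\cV_u$, the section $e^{u/z}\frs_E$ has moderate growth on a sector $|\arg z-\phi|<\pi/2+\epsilon$. The conjecture states that $K=\bigoplus_u(\cV_u\cap K)$.

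\begin{prop}\label{prop:conj}
Suppose that $X$ is $\hGamma$-integral.
\begin{enumerate}
\item The equality $K=\bigoplus_u(\cV_u\cap K)$ holds for all $\tau\in H^2(X,\bC)$ and $\phi$ as above.
\item If $(c_1\star_\tau)$ has a simple rightmost eigenvalue $u$, then $A_X(\tau)$ is proportional to $\hGamma_X\Ch(V)$ for some $V\in K$ with $\chi(V,V)=\pm1$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) By \eqref{eq:hom} we may assume that $\phi=-\pi/2$. Distinct eigenvalues then have distinct real parts, and the sector contains the rays $\arg z=0$ and $\arg z=-\pi$. With $a=-\Re u$ we get
\[
\cV_u\subset F^a_\tau\cap F^{-a}_{\tau+\pi\iu c_1}=F^a_\tau\cap{}^\perp(F_\tau^{<a}).
\]
Since $F_\tau^{<a}$ is unimodular, the right side is rational, and its lattice points form a complement to $F^{<a}_\tau\cap K$ in $F^a_\tau\cap K$. Its dimension is the multiplicity of $u$, so it equals $\cV_u$.

(2) The space $F_\tau^{-\Re u}$ is a line, and by definition $A_X(\tau)$ spans its image under $\hGamma_X\Ch$. Let $V$ generate its intersection with $K$.
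\end{proof}

Conversely, for $\phi=-\pi/2$ each $F^a_\tau$ is a sum of spaces $\cV_u$. So the equality in (1) forces $F^a_\tau$ to be unimodular.

\section{Growth of flat sections over the K\"ahler moduli space}\label{sec:growth}

Growth rates of solutions of singularly perturbed equations were studied as functions of the base point by Katzarkov, Noll, Pandit and Simpson \cite{KNPS}, in the language of harmonic maps to buildings. We need only a few elementary facts, which we prove directly. We write $\rho(A)$ for the spectral radius of an operator $A$.

\subsection{Plurisubharmonicity of the growth rate}

\begin{lemma}\label{lem:lip}
For $E\neq0$, the function $\tau\mapsto g_\tau(E)$ is plurisubharmonic. It is locally Lipschitz, uniformly in $E$, and
\begin{equation}\label{eq:lip}
|g_{\tau+\xi}(E)-g_\tau(E)|\le\int_0^1\rho(\xi\star_{\tau+s\xi})\,ds .
\end{equation}
The subspace $F^a_\tau$ is locally constant on the set of pairs $(\tau,a)$ such that $a$ is not an exponent at $\tau$.
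\end{lemma}

\begin{proof}
For $z>0$ the function $z\log\|\frs_E(\tau,z)\|$ is plurisubharmonic in $\tau$. By \eqref{eq:flat}, its derivative in the direction $\xi$ is bounded by the operator norm of $(\xi\star_\tau)$, independently of $z$ and $E$. So the convergence to $g_\tau(E)$ is locally uniform, and the limit is plurisubharmonic with the same Lipschitz bound.

The limit does not depend on the norm. Near a given point we can choose a norm for which the operator norm of $(\xi\star_\tau)$ is arbitrarily close to its spectral radius. This gives \eqref{eq:lip}. The last assertion follows from the uniform Lipschitz bound, because $g_\tau(E)$ is always an exponent.
\end{proof}

For the first step of the filtration, the local constancy appears in \cite{HKLSu}. The next lemma is the classical inequality for the Phragm\'en--Lindel\"of indicator.

\begin{lemma}\label{lem:ind}
Let $E\ne0$ and put $h(\theta)=g_{\tau+\iu\theta c_1}(E)$. Then $h(0)+h(\pi)\ge0$. If equality holds, then $h$ is a linear combination of $\cos\theta$ and $\sin\theta$ on $[0,\pi]$. In particular, $\chi$ is nondegenerate on every $F^a_\tau$.
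\end{lemma}

\begin{proof}
By \eqref{eq:gsym} and Lemma \ref{lem:lip}, $e^sh(\theta)$ is subharmonic in $s+\iu\theta$. So $\nu=h''+h$ is a positive measure. The first two assertions follow from
\[
\int_{[0,\pi]}\sin\theta\,d\nu=h(0)+h(\pi).
\]
By Lemma \ref{lem:dual}, a nonzero element of $F^a_\tau\cap{}^\perp(F^a_\tau)$ would satisfy $h(0)\le a$ and $h(\pi)<-a$. This is impossible.
\end{proof}

\subsection{Walls}\label{subsec:walls}

Let $\Sigma\subset H^2(X,\bC)$ be the proper analytic subset on which the number of distinct eigenvalues of $(c_1\star_\tau)$ is not maximal. Locally on its complement, the distinct eigenvalues are holomorphic functions $u_i$ of constant multiplicity, and $\partial_{c_1}u_i=u_i$. Hence for $i\ne j$ the \emph{wall} $\{\Re(u_i-u_j)=0\}$ is a smooth real-analytic hypersurface. The function $\Re(u_i-u_j)$ has nonzero derivative on it in the direction $\iu c_1$.

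Call $\tau_0\notin\Sigma$ \emph{regular} if all walls through $\tau_0$ coincide near $\tau_0$. The points that are not regular form a closed set. It is contained in a countable union of real-analytic sets of codimension at least two.

A regular point $\tau_0$ lying on a wall has a small connected neighbourhood $U$ which the wall divides into two connected open sets $U_\pm$. We label them so that $\tau_0\pm\iu\epsilon c_1\in U_\pm$ for small $\epsilon>0$. If $\tau_0$ lies on no wall, we put $U_\pm=U$. By Lemma \ref{lem:lip}, the flag underlying $F_\tau$ is constant on $U_+$ and on $U_-$.

\begin{lemma}\label{lem:basis}
There is a basis $e_1,\dots,e_N$ of $K_\bC$ such that each $g_\tau(e_j)$ is pluriharmonic on $U$ and
\begin{equation}\label{eq:adapted}
g_\tau\Big(\sum_j x_je_j\Big)=\max_{j:\,x_j\ne0}g_\tau(e_j)\qquad(\tau\in U).
\end{equation}
\end{lemma}

\begin{proof}
Choose a basis adapted to both flags. Then \eqref{eq:adapted} and the identity
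\[
\sum_jg_\tau(e_j)=-\Re\operatorname{tr}(c_1\star_\tau)
\]
hold on $U_+\cup U_-$, and by continuity on $U$. The summands are plurisubharmonic and their sum is pluriharmonic. Hence each summand is pluriharmonic.
\end{proof}

\begin{lemma}\label{lem:remove}
Let $\Psi$ be a locally Lipschitz function on $H^2(X,\bC)$ which is plurisubharmonic near every regular point. Then $\Psi$ is plurisubharmonic.
\end{lemma}

\begin{proof}
Let $\varphi\ge0$ be a test function, and let $Z$ be the set of points of its support that are not regular. This compact set has Hausdorff measure zero in real codimension one. So there are smooth functions $0\le\eta_\epsilon\le1$, equal to $1$ near $Z$, with $\int(\eta_\epsilon+|\nabla\eta_\epsilon|)\to0$. The gradient of $\Psi$ is locally bounded. Therefore, for every complex direction $\xi$,
\[
-\int\partial_\xi\Psi\cdot\bar\partial_\xi\varphi
=-\lim_{\epsilon\to0}\int\partial_\xi\Psi\cdot\bar\partial_\xi\big((1-\eta_\epsilon)\varphi\big)\ge0 .\qedhere
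\]
\end{proof}

\section{The maximum principle}\label{sec:max}

\subsection{The rationality defect}

Taking $\sigma=\mathrm{id}$ shows that $\Delta\ge0$. We have $\Delta(\tau)=0$ if and only if every $F^a_\tau$ is stable under $\Aut(\bC)$. The fixed field of $\Aut(\bC)$ is $\bQ$. Considering the reduced echelon basis, we see that a subspace is stable if and only if it is rational.

\begin{thm}\label{thm:Delta}
The function $\Delta$ is locally Lipschitz and plurisubharmonic.
\end{thm}

\begin{proof}
It is locally Lipschitz by Lemma \ref{lem:lip}. Near a regular point choose a basis as in Lemma \ref{lem:basis}. For $E=\sum_jx_je_j$ we have $\sigma E=\sum_j\sigma(x_j)\sigma e_j$. Hence, by \eqref{eq:adapted},
\[
g_\tau(\sigma E)\le\max_{j:\,x_j\ne0}g_\tau(\sigma e_j)\le g_\tau(E)+\max_j\big(g_\tau(\sigma e_j)-g_\tau(e_j)\big).
\]
It follows that $\Delta(\tau)=\sup_{\sigma,j}\big(g_\tau(\sigma e_j)-g_\tau(e_j)\big)$ on $U$. Each term is a plurisubharmonic function minus a pluriharmonic one, and the supremum is continuous. So $\Delta$ is plurisubharmonic on $U$. Now apply Lemma \ref{lem:remove}.
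\end{proof}

\subsection{The integrality defect}

In this subsection we assume that $X$ is $\hGamma$-rational. By Lemma \ref{lem:ind}, $\disc(F^a_\tau)$ is a positive integer. It equals $1$ when $F^a_\tau$ is $0$ or $K_\bC$. So $\Phi$ is finite and nonnegative, and $\Phi(\tau)=0$ if and only if every $F^a_\tau$ is unimodular.

\begin{lemma}\label{lem:bounded}
The integers $\disc(F^a_\tau)$ are bounded independently of $(\tau,a)$, and $\Phi$ is locally Lipschitz.
\end{lemma}

\begin{proof}
Tensoring with a line bundle is an isometry of $K$. By \eqref{eq:gsym}, $\disc(F^a_\tau)$ therefore depends only on $a$ and on the point $e^\tau$ of the torus $H^2(X,\bZ)\otimes\bC^\times$. It is locally constant on the set of pairs $(e^\tau,a)$ such that $a$ is not an exponent. This set is semialgebraic, since $(c_1\star_\tau)$ is a Laurent polynomial in $e^\tau$. So it has finitely many components, and the first assertion follows.

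By Lemma \ref{lem:lip}, the set of $a$ with $F^a_\tau\neq F^a_{\tau'}$ has measure $O(|\tau-\tau'|)$, locally uniformly. This gives the second assertion.
\end{proof}

\begin{thm}\label{thm:Phi}
The function $\Phi$ is plurisubharmonic.
\end{thm}

\begin{proof}
By Lemmas \ref{lem:remove} and \ref{lem:bounded}, we may work near a regular point $\tau_0$. It suffices to treat the contribution to the integral of a small fixed interval around one exponent $a_0$ at $\tau_0$. Put
\[
F'=F^{<a_0}_{\tau_0},\qquad Q=F^{a_0}_{\tau_0}\cap{}^\perp F'.
\]
Then $F^{a_0}_{\tau_0}=F'\oplus Q$ by Lemma \ref{lem:ind}. Let $\Lambda\subset Q$ be the projection of $F^{a_0}_{\tau_0}\cap K$ along $F'$. For a rational subspace $A\subset Q$, let $D(A)$ be the absolute value of the determinant of $\chi$ on $A\cap\Lambda$. Since $\chi(A,F')=0$, we have
\[
\disc(F'\oplus A)=\disc(F')\,D(A).
\]

Let $u_1,\dots,u_l$ be the distinct eigenvalues with $-\Re u_k(\tau_0)=a_0$, and put $g_k=-\Re u_k$. Number them so that $g_1<\dots<g_l$ on $U_+$. Then $g_1>\dots>g_l$ on $U_-$. For $1\le k<l$ define $A_k,B_k\subset Q$ by
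\[
F^{g_k(\tau)}_\tau=F'\oplus A_k\quad(\tau\in U_+),\qquad
F^{g_{k+1}(\tau)}_\tau=F'\oplus B_k\quad(\tau\in U_-).
\]
Their dimensions add up to $\dim Q$.

We claim that $\chi(A_k,B_k)=0$. Let $0\ne E\in A_k$ and $h(\theta)=g_{\tau_0+\iu\theta c_1}(E)$. As $E\in Q$, Lemma \ref{lem:dual} gives $h(0)\le a_0$ and $h(\pi)\le-a_0$. For small $\theta>0$ we have
\[
h(\theta)=-\Re\big(e^{\iu\theta}u_i(\tau_0)\big)\quad\text{for some }i\le k.
\]
By Lemma \ref{lem:ind}, this formula holds on all of $[0,\pi]$. Now take $\tau=\tau_0-\iu\epsilon c_1\in U_-$. Then $g_{\tau+\pi\iu c_1}(E)=h(\pi-\epsilon)=-g_i(\tau)$. For $E'\in B_k$ we have $g_\tau(E')\le g_{k+1}(\tau)<g_i(\tau)$. So $\chi(E,E')=0$ by Lemma \ref{lem:dual}, which proves the claim.

Since $\chi$ is nondegenerate on $A_k$, it follows that $Q=A_k\oplus B_k$. Let $m_k\ge1$ be the index of $(A_k\cap\Lambda)\oplus(B_k\cap\Lambda)$ in $\Lambda$. The claim gives
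\begin{equation}\label{eq:index}
D(A_k)D(B_k)=m_k^2\,D(Q).
\end{equation}
Up to one and the same constant, the contribution of our interval to $\Phi$ equals $\Phi_+$ on $U_+$ and $\Phi_-$ on $U_-$, where
\begin{align*}
\Phi_+&=\sum_{k<l}(g_{k+1}-g_k)\log D(A_k)-g_l\log D(Q),\\
\Phi_-&=\sum_{k<l}(g_k-g_{k+1})\log D(B_k)-g_1\log D(Q).
\end{align*}
Both functions are pluriharmonic on $U$. By \eqref{eq:index},
\[
\Phi_+-\Phi_-=2\sum_{k<l}(g_{k+1}-g_k)\log m_k .
\]
This is nonnegative on $U_+$ and nonpositive on $U_-$. So the contribution is a constant plus $\max(\Phi_+,\Phi_-)$, which is plurisubharmonic.
\end{proof}

\subsection{The obstruction class}

Let $\Psi$ be $\Delta$, or $\Phi$ when $X$ is $\hGamma$-rational. By \eqref{eq:gsym}, $\Psi$ is invariant under translation by $2\pi\iu H^2(X,\bZ)$. For $\Delta$ this uses the fact that tensoring with a line bundle commutes with $\Aut(\bC)$. So we can define
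\[
M_\Psi(x)=\max_{y\in H^2(X,\bR)}\Psi(x+\iu y),\qquad x\in H^2(X,\bR).
\]

\begin{thm}\label{thm:gamma}
If $\Psi$ is not identically zero, then there are $c>0$ and $\gamma\in\ovNE(X)$ such that $c_1\cdot\gamma=1$ and $M_\Psi(x)\ge c\,e^{x\cdot\gamma}$ for all $x$.
\end{thm}

\begin{proof}
Write $M=M_\Psi$. The function $\tau\mapsto M(\Re\tau)$ is a continuous supremum of translates of $\Psi$, so it is plurisubharmonic. Hence $M$ is convex. By \eqref{eq:gsym},
\[
M(x+sc_1)=e^sM(x).
\]
Therefore $\log M(x)\le s$ if and only if $M(x-sc_1)\le1$. This shows that the epigraph of $\log M$ is convex. A convex function from a vector space to $[-\infty,\infty)$ is either finite everywhere or identically $-\infty$. So $\log M$ is finite and convex.

Let $\gamma$ be a subgradient of $\log M$ at $0$. Then $M(x)\ge M(0)e^{x\cdot\gamma}$. Taking $x=sc_1$ with $s$ of both signs gives $c_1\cdot\gamma=1$.

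If $-\Re\tau$ is nef, then $|e^{\tau\cdot\bfd}|\le1$ for all effective $\bfd$. So the exponents are bounded on this region, and hence so is $\Psi$; for $\Phi$ we use Lemma \ref{lem:bounded}. Thus $\gamma$ is nonnegative on the nef cone.
\end{proof}

\section{Behaviour near the boundary of the K\"ahler moduli space}\label{sec:boundary}

Let $f\colon X\to Y$ be a tame morphism. We use the notation of Section \ref{subsec:exc} with $\kappa=f^*c_1(Y)$.

\subsection{A spectral estimate}

\begin{prop}\label{prop:spectral}
There is a constant $C$ such that $\rho(\kappa\star_{\tau-s\kappa})\le Ce^{-s}$ for all $s\ge0$ and $\tau\in\iu H^2(X,\bR)$.
\end{prop}

\begin{proof}
Let $k\ge1$. By the splitting axiom, the coefficient of $e^{\tau\cdot\bfd}$ in $((\kappa\star_\tau)^k\alpha,\beta)$ is
\begin{equation}\label{eq:power}
\int_{[\ovcM_{0,k+2}(X,\bfd)]^{\rm virt}}\Omega\cup\ev_{k+1}^*\alpha\cup\ev_{k+2}^*\beta .
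\end{equation}
Here $\Omega$ is the product of $\ev_1^*\kappa,\dots,\ev_k^*\kappa$ and the pull-back of the point class of $\ovcM_{0,k+2}$. The point class is a product of $k-1$ boundary divisors. So $\Omega$ is the pull-back of a product of $2k-1$ divisor classes under
\[
p\colon\ovcM_{0,k+2}(X,\bfd)\to\ovcM_{0,k+2}(Y,f_*\bfd).
\]
The target of $p$ has virtual dimension $v=\kappa\cdot\bfd+\dim Y+k-1$.

We claim that \eqref{eq:power} vanishes when $2k-1>v$. If $Y$ is homogeneous, the target has actual dimension $v$ \cite{FuPa}, so $\Omega=0$. Suppose that $f$ is smooth. For a stable map $u\colon C\to X$, the map $H^1(C,u^*TX)\to H^1(C,u^*f^*TY)$ is then surjective. Consequently $p$ has a perfect relative obstruction theory compatible with the absolute ones, and the virtual class of the source is the virtual pull-back $p^!$ of that of the target \cite{Ma1,Ma2}. Since $p^!$ commutes with Chern classes, $\Omega$ annihilates the virtual class. This proves the claim.

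Thus only classes with $\kappa\cdot\bfd\ge k-\dim Y$ occur in $(\kappa\star_\tau)^k$. Put $\varepsilon=e^{-s}$. The powers of the matrix $\varepsilon^{-1}(\kappa\star_{\tau-s\kappa})$ then have poles of order at most $\dim Y$ at $\varepsilon=0$. So its eigenvalues, regarded as Puiseux series in $\varepsilon$, have nonnegative valuation. The coefficients of its characteristic polynomial are therefore polynomials in $\varepsilon$ and the $e^{\tau\cdot\bfd}$. They are bounded for $0<\varepsilon\le1$ and $\tau\in\iu H^2(X,\bR)$, and so are the eigenvalues.
\end{proof}

\subsection{Limit of the Stokes filtration}

\begin{prop}\label{prop:limit}
Suppose that $a$ is not an exponent of the exceptional connection at $\tau$. Then $F^a_{\tau-s\kappa}=F^{f,a}_\tau$ for all large $s$.
\end{prop}

\begin{proof}
On some half-plane $\Re s>s_0$, the number $a$ is not an exponent at $\tau-s\kappa$. So $F=F^a_{\tau-s\kappa}$ is constant there, and it has the same dimension as $F^{f,a}_\tau$. By \eqref{eq:gsym}, $F$ is stable under $U_{2\pi\iu}$. This operator is unipotent, so $F$ is stable under all $U_s$.

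Let $E\in F$. For large real $s$, the function
\[
y_s(t)=e^{-at}\,\frs_{U_{-s}E}(\tau-s\kappa,1/t)
\]
then tends to zero as $t\to\infty$. By \eqref{eq:ode}, it solves $y'=(A_s+\mu/t)y$ with $A_s=-(c_1\star_{\tau-s\kappa})-a$. By \eqref{eq:limit}, $y_s(t)$ converges to $y_\infty(t)=e^{-at}\frs^f_E(\tau,1/t)$ as $s\to\infty$.

The limit $A_\infty$ has no purely imaginary eigenvalue. So there is a possibly indefinite Hermitian form $\Theta$ with $\Re\Theta(A_\infty y,y)\ge\|y\|^2$ for all $y$. Choose $s_1,t_1$ so large that every solution satisfies
\[
\frac{d}{dt}\Theta(y,y)\ge\|y\|^2\qquad(s_1\le s\le\infty,\ t\ge t_1).
\]
Since $y_s(t)\to0$, we get $\Theta(y_s(t),y_s(t))\le0$ for $t\ge t_1$. The same inequality follows for $y_\infty$. Hence $\|y_\infty\|^2$ is integrable on $[t_1,\infty)$, and $E\in F^{f,a}_\tau$. Comparing dimensions finishes the proof.
\end{proof}

\begin{cor}\label{cor:decay}
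If $f$ is $\hGamma$-rational, then $M_\Delta(-s\kappa)=O(e^{-s})$ as $s\to+\infty$. If $X$ is $\hGamma$-rational and $f$ is $\hGamma$-integral, then $M_\Phi(-s\kappa)=O(e^{-s})$.
\end{cor}

\begin{proof}
By Proposition \ref{prop:limit}, $g_{\tau-s\kappa}(E)$ tends to $g^f_\tau(E)$. Integrate the bound of Proposition \ref{prop:spectral} over $[s,\infty)$ and use \eqref{eq:lip}. We obtain
\[
|g_{\tau-s\kappa}(E)-g^f_\tau(E)|\le Ce^{-s}\qquad(E\ne0,\ s\ge0,\ \tau\in\iu H^2(X,\bR)).
\]
If $f$ is $\hGamma$-rational, then $g_\tau^f(\sigma E)=g^f_\tau(E)$, so $\Delta(\tau-s\kappa)\le2Ce^{-s}$.

The same estimate shows that $F^a_{\tau-s\kappa}=F^{f,a}_\tau$ for all $a$ outside a set of measure at most $2NCe^{-s}$. If $f$ is $\hGamma$-integral, the integrand of $\Phi(\tau-s\kappa)$ vanishes outside this set. It is bounded by Lemma \ref{lem:bounded}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainB}]
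By Proposition \ref{prop:limit}, every step of an exceptional Stokes filtration is a step of a Stokes filtration of $X$. This proves the ``only if'' assertions.

Suppose that every $f_i$ is $\hGamma$-rational but $\Delta\not\equiv0$. Let $\gamma$ be the class given by Theorem \ref{thm:gamma}, and put $\kappa_i=f_i^*c_1(Y_i)$. By Corollary \ref{cor:decay},
\[
c\,e^{-s\kappa_i\cdot\gamma}\le M_\Delta(-s\kappa_i)=O(e^{-s}).
\]
Hence $\kappa_i\cdot\gamma\ge1=c_1\cdot\gamma$. This says that $-K_{X/Y_i}\cdot\gamma\le0$ for every $i$. So an ample class is nonpositive on the nonzero class $\gamma\in\ovNE(X)$, a contradiction. Thus $X$ is $\hGamma$-rational.

If every $f_i$ is $\hGamma$-integral, the same argument applied to $\Phi$ now gives $\Phi\equiv0$.
\end{proof}

\begin{remark}
Every contraction of $X$ can be used in Theorem \ref{mainB}. Suppose that it is defined by a globally generated line bundle $L$ and has $m$-dimensional image. Then $m+1$ general sections of $L$ give a tame morphism $X\to\bP^m$ which contracts the same curves. Its relative anticanonical class is $c_1(X)-(m+1)c_1(L)$.
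\end{remark}

\section{Relative complete intersections}\label{sec:CI}

\begin{defn}\label{def:CI}
Let $Y$ be a smooth projective variety and let $\pi\colon P\to Y$ be the bundle of lines in a vector bundle $W$ of rank $r$. Let $\cN$ be a direct sum of bundles of the form $\pi^*W'\otimes\cO(e)$ with $e\ge1$; we allow $\cN=0$. Put $\xi=c_1(\cO(1))$, and write the Chern roots of $W$ and $\cN$ as $\lambda_i$ and $d_j\xi+\omega_j$. Suppose that $\iota\colon X\hookrightarrow P$ is the zero locus of a transverse section of $\cN$. Put $f=\pi\circ\iota$, and suppose that $H^2(X,\bC)=\bC\xi\oplus f^*H^2(Y,\bC)$. We then call $f$ a \emph{relative complete intersection of index} $m=r-\sum_jd_j$.
\end{defn}

The fibres of $f$ may be singular and may jump in dimension.

\begin{thm}\label{thm:CI}
Let $X$ be a Fano manifold and let $f\colon X\to Y$ be a relative complete intersection of index $m\ge2$. Then $f$ is $\hGamma$-integral.
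\end{thm}

The proof uses Mellin--Barnes integrals. These were used in \cite{GGI,SaSh} when $Y$ is a point, and in \cite{ShSh}, which treats projective bundles. Thanks to Lemma \ref{lem:dual}, we need them only where they converge.

\subsection{The exceptional spectrum}

Write $\tau=\xi\log q+f^*\eta$, and in this section abbreviate $\star^f_\tau$ to $\star$. All marked points of a contracted curve have the same image in $Y$. So $\star$ and $S^f$ are linear over $H^\bullet(Y)$, and
\[
S^f(\tau,z)=e^{-f^*\eta/z}S^f(\xi\log q,z).
\]
Note that $c_1-m\xi\in f^*H^2(Y)$.

Since $m\ge2$, Givental's equivariant mirror theorem \cite[\S9]{Giv96} has trivial mirror map. By the splitting principle and the functoriality of virtual classes \cite{KiKP}, it gives
\[
S^f(\xi\log q,z)^{-1}1=q^{\xi/z}\sum_{d\ge0}q^d\,
\frac{\prod_j\prod_{k=1}^{d_jd}(d_j\xi+\omega_j+kz)}{\prod_i\prod_{k=1}^d(\xi+\lambda_i+kz)} .
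\]
Put $\nabla=zq\partial_q+(\xi\star)$. The hypergeometric equation for this series becomes
\begin{equation}\label{eq:qde}
\Big(\prod_i(\nabla+\lambda_i)-q\prod_j\prod_{k=1}^{d_j}(d_j\nabla+\omega_j+kz)\Big)1=0 .
\end{equation}
Define $w$, together with its argument, by $m\log w=\log q+\sum_jd_j\log d_j$.

\begin{lemma}\label{lem:spec}
Every nonzero eigenvalue of $(c_1\star)$ has the form $mwe^{-2\pi\iu k/m}$ with $k\in\bZ$. Its multiplicity is at most $\dim H^\bullet(Y)$.
\end{lemma}

\begin{proof}
Put $H_{\rm amb}=\iota^*H^\bullet(P)$. We first show that
\begin{equation}\label{eq:amb}
\xi\star\alpha-\xi\cup\alpha\in H_{\rm amb}\qquad\text{for all }\alpha\in H^\bullet(X).
\end{equation}
Let $M$ be the smooth stack of two-pointed genus-zero stable maps of degree $d\ge1$ to the fibres of $\pi$. Let $\cN_d$ be the bundle on $M$ with fibre $H^0(C,u^*\cN)$ at $u\colon C\to P$. By \cite{KiKP}, the virtual class for $X$ is the localized Euler class of $\cN_d$. Let $Z_X$ be its push-forward to $X\times X$. This is a cycle class of dimension $n+md-1$.

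Over the complement of the diagonal of $P\times P$, the map $\cN_d\to\ev_1^*\cN\oplus\ev_2^*\cN$ is surjective. Push forward the Euler class of its kernel, and extend the result to a cycle class $Z$ on $P\times P$. By the multiplicativity of localized Euler classes, $Z_X$ and $(\iota\times\iota)^*Z$ agree away from the diagonal of $X\times X$. The diagonal has dimension $n<n+md-1$, so they agree everywhere. This proves \eqref{eq:amb}.

By \eqref{eq:amb}, $(\xi\star)$ preserves $H_{\rm amb}$ and is nilpotent on the quotient. By induction on the degree, $H_{\rm amb}$ is generated by $\xi$ as an $H^\bullet(Y)$-algebra under $\star$. Setting $z=0$ in \eqref{eq:qde} shows that it is a quotient of
\[
H^\bullet(Y)[x]\Big/\Big(\prod_i(x+\lambda_i)-q\prod_j(d_jx+\omega_j)^{d_j}\Big).
\]
On this ring $x$ has characteristic polynomial $(x^r-w^mx^{r-m})^{\dim H^\bullet(Y)}$. Finally, $(c_1\star)$ differs from $m(\xi\star)$ by a commuting nilpotent operator.
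\end{proof}

\subsection{The flat section of the structure sheaf}

\begin{lemma}\label{lem:MB}
If $|\arg w|<\pi/2$, then $g^f_\tau(f^*E)\le-m\Re w$ for every $E\in K^0(Y)$.
\end{lemma}

\begin{proof}
Set $z=1$ and put
\[
A(p)=\prod_i(p+\lambda_i),\qquad B(p)=\prod_j\prod_{k=1}^{d_j}(d_jp+\omega_j+k),
\]
\[
G(p)=\frac{\prod_i\Gamma(p+\lambda_i)}{\prod_j\Gamma(1+d_jp+\omega_j)} .
\]
These are expanded in the Chern roots and take values in $H^\bullet(Y)$. They satisfy $B(p)G(p+1)=A(p)G(p)$. The function $R(p)=q^{-p}A(p)G(p)$ is holomorphic for $\Re p>-1$. The vector
\[
v(p,q)=\frac{A(\nabla)-A(p)}{\nabla-p}\,1-q\,\frac{B(\nabla)-B(p-1)}{\nabla-p+1}\,1\ \in H^\bullet(X)
\]
is a polynomial in $p$ and $q$. By \eqref{eq:qde},
\[
\nabla\big(q^{-p}G(p)v(p,q)\big)=R(p-1)-R(p).
\]
By Stirling's formula, the integral
\[
y(q)=\frac1{2\pi\iu}\int_{1-\iu\infty}^{1+\iu\infty}q^{-p}G(p)\,v(p,q)\,dp
\]
converges for $|\arg w|<\pi/2$. A shift of contour gives $\nabla y=0$. Hence $y=S^f(\xi\log q,1)\alpha$ for a constant class $\alpha$.

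To find $\alpha$, move the contour to $\Re p=-1/2$ and let $q\to+0$. Since $A(\xi)=0$, we have $v(p,0)=A(p)/(p-\xi)$. The residue at $p=0$ gives $y=R(\xi)+O(q^{1/2})$. Therefore
\[
\alpha=\frac{\prod_i\Gamma(1+\xi+\lambda_i)}{\prod_j\Gamma(1+d_j\xi+\omega_j)}=\frac{\hGamma_X}{f^*\hGamma_Y}.
\]
By \eqref{eq:hom} and linearity over $H^\bullet(Y)$, the section $\frs^f_{f^*E}(\tau,1/t)$ is obtained from $y(qt^m)$ by applying an operator of polynomial growth in $t$.

It remains to bound $y(qt^m)$ for large $t$. Move the contour to $p=t\zeta$ with $\Re\zeta=\Re w$. By Stirling's formula, the integrand is bounded by a polynomial in $t$ and $|\zeta|$ times $e^{mt\varphi(\zeta)}$, where
\[
\varphi(\zeta)=\Re\big(\zeta\log(\zeta/w)-\zeta\big).
\]
Along the contour, the derivative of $\varphi$ with respect to $\Im\zeta$ is $\arg w-\arg\zeta$. So $\varphi$ takes its maximum $-\Re w$ at $\zeta=w$, and it decreases at least linearly towards both ends. Thus $\|y(qt^m)\|=O(t^Ce^{-mt\Re w})$ for some $C$.
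\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:CI}]
First let $a<0$. Let $I$ be the set of integers $k$ such that
\[
|\arg w-2\pi k/m|<\pi/2,\qquad -m\Re(we^{-2\pi\iu k/m})\le a.
\]
It consists of at most $m$ consecutive integers. By Lemma \ref{lem:MB} and \eqref{eq:mon}, $F^{f,a}_\tau$ contains $f^*K^0(Y)\otimes\cO(k)$ for all $k\in I$. By Lemma \ref{lem:spec}, its dimension is at most $|I|\dim H^\bullet(Y)$.

The Koszul resolution of $\cO_X$ on $P$ gives $Rf_*\cO_X=\cO_Y$ and $Rf_*\cO_X(-k)=0$ for $0<k<m$. Hence the Gram matrix of $\chi$ on $\bigoplus_{k\in I}f^*K^0(Y)\otimes\cO(k)$ is block triangular. Each diagonal block is the Euler pairing of $Y$, which is unimodular modulo torsion. So these classes span $F^{f,a}_\tau$, and this space is unimodular.

For $a\ge0$, Lemma \ref{lem:dual} expresses $F^{f,a}_\tau$ as the orthogonal of a space $F^{f,b}_{\tau+\pi\iu c_1}$ with $b<0$. It is therefore unimodular as well.
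\end{proof}

\begin{proof}[Proof of Corollary \ref{mainC}]
We may discard those $f_i$ that are isomorphisms. The image of a Fano manifold under a smooth morphism is Fano \cite{KMM}, so every $f_i$ is tame. A projective bundle is the case $\cN=0$ of Definition \ref{def:CI}. Now combine Theorem \ref{thm:CI}, Theorem \ref{mainB} and Proposition \ref{prop:conj}.
\end{proof}

\subsection{Examples}

\begin{example}\label{ex:two}
Let $X$ have Picard number two, and let its extremal contractions $f_1,f_2$ be as in Corollary \ref{mainC}. Let $\ell_i$ be a curve contracted by $f_i$, and put $C_{ij}=-K_{X/Y_i}\cdot\ell_j$. Suppose that $C_{12},C_{21}\le0$. Then the ampleness hypothesis is equivalent to $\det(C_{ij})>0$. This is the analogue of the finite type condition for a Cartan matrix.
\end{example}

\begin{example}
For a complete flag variety $G/B$, the relative anticanonical classes of the elementary $\bP^1$-bundles are the simple roots. The ample class $c_1(G/B)$ is the sum of the positive roots. So the hypothesis of Corollary \ref{mainC} is satisfied.
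\end{example}

\begin{example}
Let $X\subset\bP^a\times\bP^b$ be a smooth complete intersection of dimension at least three, cut out by ample divisors whose bidegrees add up to $(d,e)$. Suppose that $d<a$, $e<b$ and
\[
\frac d{a+1}+\frac e{b+1}<1 .
\]
By the Lefschetz theorem, both projections are relative complete intersections of index at least two. Their relative anticanonical classes have bidegrees $(-d,b+1-e)$ and $(a+1-d,-e)$. The displayed inequality is the condition of Example \ref{ex:two}. Hence $X$ is $\hGamma$-integral. The conclusion concerns the whole lattice $K$, including the classes that do not come from $\bP^a\times\bP^b$, and it requires no semisimplicity. The case $d=e=1$ is that of Milnor hypersurfaces, for which the stronger Gamma conjecture II is proved in \cite{HKLSo}.
\end{example}

\end{document}
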